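# Fisher–Hartwig asymptotics for the Ginibre ensemble: complex exponents, merging singularities and the edge

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the asymptotics of the joint moments of the characteristic polynomial of a complex Ginibre matrix, for any fixed number of points and for complex exponents. The points may merge with each other and with the edge of the spectrum at any rates. This proves the Painlevé IV and Painlevé V conjectures of Deaño and Simm. We also prove the conjecture of Webb and Wong in its full range of exponents.

## 1. Introduction

Let $M_N$ be an $N\times N$ matrix of independent standard complex Gaussians. Its eigenvalues fill the disc of radius $\sqrt N$. The planar Fisher–Hartwig problem asks for the asymptotics of $\mathbb E\prod_{j=1}^m|\det(M_N-a_j)|^{2\nu_j}$. We speak of a charge $\nu_j$ at $a_j$.

### Previous results

- Webb and Wong [WW] treated one charge in the bulk with $\operatorname{Re}\nu>-1$. They conjectured a formula for several charges with $\operatorname{Re}\nu_j>-1$, together with a linear statistic.
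- Bourgade, Dubach, Hartung and Keles [BDHK] proved that formula for real $\nu_j\ge0$, and for general potentials. Their charges stay at distance $N^\kappa$ from each other and from the edge, and their relative error is $O(N^{-\kappa/10})$. They note that their proof extends to a complex neighbourhood of these exponents. They leave open the full range $\operatorname{Re}\nu_j>-1$ and the microscopic regimes.
- Deaño and Simm [DS] treated the edge and merging charges for integer exponents, and also two merging charges when one is an integer and the other sits at the origin. They found Painlevé IV for one charge at the edge and Painlevé V for two charges in the bulk. They conjectured both results for general exponents, after their Theorems 1.3 and 1.5.
- Bertola, Elias Rebelo and Grava [BEG] found Painlevé IV in the orthogonal polynomials for one charge at the edge, in a restricted range of exponents.

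Forthcoming work of Lee and Yang on fractional merging in the bulk is announced in [BDHK]. I have not seen it, and it may overlap with Theorem 2(b).

### Notation

Put $dA=d^2z/\pi$, $\langle z\rangle=\max(1,|z|)$, $s=\sum\nu_j$, $s_J=\sum_{j\in J}\nu_j$, $a_J=(a_j)_{j\in J}$ and $r_0=\max|a_j|$. Let $G$ be the Barnes function. Define $T_N$ and $R_N$ by

$$\mathbb E\prod_j|\det(M_N-a_j)|^{2\nu_j}=\frac{G(N+1+s)}{G(N+1)}\prod_j\frac{e^{\nu_j|a_j|^2}}{G(1+\nu_j)}\;T_N(a),\qquad R_N=T_N\prod_{i<j}\langle a_i-a_j\rangle^{2\nu_i\nu_j}.$$

Recall that

$$G(N+1+s)/G(N+1)=(2\pi)^{s/2}N^{Ns+s^2/2}e^{-Ns}\,(1+O(1/N)).\tag{1}$$

Negative charges cannot merge freely, since the moment may diverge. So fix $\delta>0$ and a family $\mathcal J$ of subsets of $\{1,\dots,m\}$ containing all singletons. Call $a$ *admissible* if every nonempty $J$ with $\operatorname{diam}a_J<\delta$ belongs to $\mathcal J$. Put

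$$\Omega=\{\nu\in\mathbb C^m:\operatorname{Re}s_J>-1\text{ for all }J\in\mathcal J\}.$$

Taking only singletons allows all $\operatorname{Re}\nu_j>-1$, for $\delta$-separated points. Taking all subsets allows all configurations.

Fix also $L\ge0$. All estimates and limits are locally uniform in $\nu$. The constants $c,C>0$ do not depend on $N$ or $a$.

Set

$$\omega(z)=e^{-|z|^2}\prod_j|z-a_j|^{2\nu_j}.$$

We write $\nu\ge0$ when all $\nu_j\ge 0$. In that case let $H$ be the space of entire functions in $L^2(\omega\,dA)$, and $B=B_a$ its reproducing kernel.

For a configuration $u$ with $\nu\ge0$, put $W(\zeta)=\prod(\zeta-u_j)^{\nu_j}$, with principal branches, and $e_t(\zeta)=e^{\zeta^2/2-t\zeta+t^2/4}$. Define

$$\mathcal E_u(t,t')=(2\pi)^{-3/2}\iint\Big[W(\zeta)B_u(\zeta,\zeta')\overline{W(\zeta')}-e^{\zeta\bar\zeta'}\Big]e_t(\zeta)\overline{e_{t'}(\zeta')}\,|d\zeta||d\zeta'|.\tag{2}$$

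The integrals run over any vertical lines with real part at least $1+\max\operatorname{Re}u_j$.

### Results

**Theorem 1.** (a) For admissible $a$, the limit $R(a)=\lim_N R_N(a)$ exists and is holomorphic in $\nu\in\Omega$. It is invariant under translations and rotations, is bounded uniformly in $a$, and equals $1$ if $m\le1$. For every partition $I\sqcup J$ of the indices,

$$R(a)=R(a_I)R(a_J)+O\big(e^{-c\operatorname{dist}(a_I,a_J)}\big).\tag{3}$$

If $N\ge m$ and $r_0\le\sqrt N+L$, then

$$R_N(a)=R(a)+O\big(e^{-c(\sqrt N-r_0)}\big).\tag{4}$$

(b) For admissible $u$, the function $R^{\rm e}(u)=R(u)\det(1+\mathcal E_u)_{L^2(0,\infty)}$ extends holomorphically from $\nu\ge0$ to $\Omega$.

Let $a=a^{(N)}$ be admissible. Suppose the indices split into clusters $J_k$ with centres $v_k=v_k^{(N)}$, where $|v_k-v_l|\to\infty$ for $k\ne l$, and each cluster is of one of two types:

- *bulk:* $\sqrt N-|v_k|\to\infty$, and $a_j-v_k\to u_j$ for $j\in J_k$;
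- *edge:* $v_k=\sqrt Ne^{i\theta_k}$, and $e^{-i\theta_k}(a_j-v_k)\to u_j$ for $j\in J_k$.

Then, for $\nu\in\Omega$,

$$R_N(a)\longrightarrow\prod_{\rm bulk}R(u_{J_k})\prod_{\rm edge}R^{\rm e}(u_{J_k}).\tag{5}$$

The limit is strictly positive for real $\nu\in\Omega$.

Every sequence of configurations with $r_0\le\sqrt N+L$ has a subsequence as in (b), so the theorem covers all regimes in this disc. If the charges are at distance at least $d$ from each other and from the edge, (a) gives $R_N=1+O(e^{-cd})$.

Write $T=\lim T_N$, and let $D_\nu$ be the parabolic cylinder function.

**Theorem 2 (the Deaño–Simm conjectures).** (a) Let $m=1$ and $\operatorname{Re}\nu>-1$. Uniformly for $|z|\le1+L/\sqrt N$,

$$R_N(\sqrt Nz)=F_\nu\big(\sqrt N(1-|z|^2)\big)+o(1),$$

where $F_\nu(x)=\det(1-\mathcal K_\nu)_{L^2(x,\infty)}$ and

$$\mathcal K_\nu(t,t')=\frac{D_\nu(t)D_{\nu-1}(t')-D_{\nu-1}(t)D_\nu(t')}{\sqrt{2\pi}\,\Gamma(\nu)\,(t-t')}.$$

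The function $\sigma=F_\nu'/F_\nu$ solves $(\sigma'')^2+4(\sigma')^2(\sigma'+\nu)=(x\sigma'-\sigma)^2$.

(b) Let $m=2$ and $\nu=(\alpha,\beta)$, with $\operatorname{Re}\alpha,\operatorname{Re}\beta>-1$. Write $T(a_1,a_2)=x^{-\alpha\beta}F_{\alpha,\beta}(x)$, where $x=|a_1-a_2|^2>0$. Then $F_{\alpha,\beta}$ is smooth, and $\sigma=xF'_{\alpha,\beta}/F_{\alpha,\beta}$ solves

$$(x\sigma'')^2=\big(\sigma-x\sigma'+2(\sigma')^2+(\alpha+\beta)\sigma'\big)^2-4(\sigma')^2(\sigma'+\alpha)(\sigma'+\beta).\tag{6}$$

As $x\to\infty$, $F_{\alpha,\beta}=1+O(e^{-c\sqrt x})$. If $\operatorname{Re}(\alpha+\beta)>-1$, then $F_{\alpha,\beta}\sim x^{\alpha\beta}G(1+\alpha)G(1+\beta)/G(1+\alpha+\beta)$ as $x\to0$.

Both equations hold away from the zeros of $F$. For real exponents there are no zeros.

**Theorem 3 (the Webb–Wong conjecture).** Let $z_1,\dots,z_m$ be fixed distinct points of the open unit disc, and let $\operatorname{Re}\nu_j>-1$. Let $f$ be real and continuous, with compact support in that disc. Write $\operatorname{Tr}f$ for the sum of $f$ over the eigenvalues of $M_N/\sqrt N$. Then

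$$\frac{\mathbb E\big[e^{\operatorname{Tr}f}\prod_j|\det(M_N/\sqrt N-z_j)|^{2\nu_j}\big]}{\mathbb E\,e^{\operatorname{Tr}f}}\sim\prod_j\frac{(2\pi)^{\nu_j/2}N^{\nu_j^2/2}e^{\nu_jN(|z_j|^2-1)-\nu_jf(z_j)}}{G(1+\nu_j)}\prod_{i<j}|z_i-z_j|^{-2\nu_i\nu_j}.$$

For smooth $f$ it is known that $\mathbb Ee^{\operatorname{Tr}f}\sim\exp\big(N\int f\,dA+\frac18\int|\nabla f|^2dA\big)$ [RV, BDHK]. Substituting this gives the formula conjectured in [WW]. Unlike [BDHK], we treat only the Gaussian potential.

### Method

For integer exponents the moment is a determinant of size $s$. Xia, Xu and Zhao [XXZ] gave a meaning to non-integer size for the GUE gap probability, as a Fredholm determinant in which Hermite functions become parabolic cylinder functions. We carry this idea over to the Ginibre moments, at finite $N$ and for any number of charges (Proposition 5). The result is a planar analogue of the Borodin–Okounkov formula [BO]. For one charge at the edge, its kernel converges to the kernel of [XXZ].

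For $\nu\ge0$, Bergman kernel estimates give exponentially small errors. Passing to complex $\nu$ costs only a polynomial factor, and the two-constants theorem absorbs this loss.

## 2. Bergman kernel estimates

In Sections 2–4 we assume $\nu\ge0$. Let $\Pi$ be the orthogonal projection onto $H$, and put

$$\mu(z)=e^{-|z|^2/2}\prod_j\langle z-a_j\rangle^{\nu_j},\qquad b(z,w)=\mu(z)B(z,w)\mu(w).$$

In this section $\omega$ may carry an extra factor $e^h$, with $h$ real, bounded and measurable. Constants then depend on $\sup|h|$. This is used only in Section 8.

**Lemma 4.** (i) If $f$ is holomorphic on the disc $D(z,1)$, then $|f(z)|^2\mu(z)^2\le C\int_{D(z,1)}|f|^2\omega\,dA$. This part holds for all real $\nu$.

(ii) $|b(z,w)|\le Ce^{-c|z-w|}$.

(iii) Suppose $|a_l-w|\ge r$ for $l\in J$, and $|z-w|\le r/2$. Let $b'$ be the kernel obtained by deleting the charges in $J$, and possibly replacing $h$ by another bounded function that agrees with it on $D(w,r)$. Then

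$$b(z,w)=\Phi\,b'(z,w)+O(e^{-cr}),\qquad \Phi=\exp\Big(-i\sum_{l\in J}\nu_l\operatorname{Arg}\frac{z-a_l}{w-a_l}\Big).$$

*Proof.* (i) The radii in $(0,1)$ that differ from every $|z-a_j|$ by at least $1/(4m)$ form a set of measure at least $1/2$. On the corresponding circles about $z$ we have $\prod|\zeta-a_j|^{2\nu_j}\asymp\prod\langle z-a_j\rangle^{2\nu_j}$. Apply the submean inequality to $|f(\zeta)e^{-\bar z(\zeta-z)}|^2$ on these circles and integrate over the radii.

(ii) Hörmander's theorem [H] says that if $\partial\bar\partial\varphi\ge1/2$, then $\bar\partial u=g$ has a solution with $\int|u|^2e^{-\varphi}\le2\int|g|^2e^{-\varphi}$. Let $\psi$ be real, smooth and bounded, with $|\nabla\psi|,|\partial\bar\partial\psi|\le1/4$. The theorem applies to

$$e^{-\varphi}=e^{-|z|^2-\psi}\prod_j(4s+1+|z-a_j|^2)^{\nu_j}\asymp\mu^2e^{-\psi}.$$

Since $\omega\le C\mu^2$, every smooth $v\in L^2(\omega)$ satisfies

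$$\operatorname{dist}^2_{L^2(\omega e^{-\psi})}(v,H)\le C\int|\bar\partial v|^2\mu^2e^{-\psi}dA.\tag{7}$$

We now twist the weight, as in [BC]. Let $k=B(\cdot,w)$ and $\psi=\varepsilon\tau\tanh\big(\sqrt{1+|z-w|^2}/\tau\big)$, with $\tau\ge1$. In $L^2(\omega e^{-\psi})$, the projection of $ke^\psi$ onto $H$ is the reproducing kernel at $w$ for that weight. By (i), its squared norm is at most $C\mu(w)^{-2}$. Pythagoras and (7) give

$$\int|k|^2e^\psi\omega\le C\mu(w)^{-2}+C\varepsilon^2\int|k|^2e^\psi\mu^2.$$

By (i), the last integral is at most $C$ times the left side, so it can be absorbed when $\varepsilon$ is small. Let $\tau\to\infty$ and apply (i) again.

(iii) By (ii) we may assume $r\ge10$. Primes refer to the modified weight. Let $g$ be a branch of $\prod_{l\in J}(\zeta-a_l)^{\nu_l}$ on $D(w,r)$, so that $\omega=|g|^2\omega'$ there. Let $\chi$ be a cutoff with bounded gradient, equal to $1$ on $D(w,r-3)$ and supported in $D(w,r-2)$.

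Put $v=\chi B'(\cdot,w)/g$ and $v'=\chi gB(\cdot,z)$. Writing out the integrals shows that $\Pi v(z)=\overline{\Pi'v'(w)}$. By (7) with $\psi=0$, together with (ii) and (i), both $v(z)-\Pi v(z)$ and $v'(w)-\Pi'v'(w)$ are $O\big(e^{-cr}/(\mu(z)\mu'(w))\big)$. The same bound therefore holds for $B'(z,w)/g(z)-\overline{g(w)}B(z,w)$, which is the claim. ∎

By (i), for fixed $a$ the norm of $H$ is equivalent to the norm with the radial weight $\langle z\rangle^{2s}e^{-|z|^2}$. So polynomials are dense in $H$, and $H$ as a set does not depend on $a$. Its scalar product is norm-continuous in $a$, so $B$ is continuous in $a$.

A change of variables gives

$$B_{a+v}(z+v,w+v)=e^{z\bar v+\bar wv+|v|^2}B_a(z,w),\qquad b_{a+v}(z+v,w+v)=e^{i\operatorname{Im}((z-w)\bar v)}b_a(z,w).\tag{8}$$

## 3. An exact Fredholm determinant

By Ginibre's eigenvalue density, the moment equals $Z_N/G(N+1)$, where

$$Z_N=\det\Big(\int z^i\bar z^k\omega\,dA\Big)_{0\le i,k<N}=\frac1{N!}\int\prod_{i<k}|z_i-z_k|^2\prod_i\omega(z_i)\,dA(z_i).$$

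Let $K_N$ be the reproducing kernel of the polynomials of degree less than $N$. By Heine's formula, $Z_NK_N(z,w)$ equals $Z_{N-1}$ computed with the weight $(z-\zeta)(\bar w-\bar\zeta)\omega(\zeta)$. In particular,

$$R_N(a)\,\mu(z)^2K_N(z,z)=R_{N-1}(a,z),\tag{9}$$

where $z$ carries charge $1$. This identity also holds for real $\nu\in\Omega$. For $z=a_j$, the right side is $1/\Gamma(1+\nu_j)$ times $R_{N-1}(a)$ with $\nu_j$ raised by $1$.

Assume $r_0\le\sqrt N+L$. Let $b_0$ be the kernel $b$ for a single charge $s$ at the origin; the corresponding $B$ is $\sum_n(z\bar w)^n/\Gamma(n+s+1)$. For $|z|,|w|\ge r_0+1$ put

$$\phi(z)=\sum_j\nu_j\operatorname{Arg}(1-a_j/z),\qquad X(z,w)=e^{i\phi(z)-i\phi(w)}b(z,w)-b_0(z,w).$$

For $n\ge N$ put $r_n=\sqrt n+L+1$. By Stirling's formula,

$$\kappa_n:=\frac{\Gamma(n+s+1)^{1/2}e^{r_n^2/2}}{2\pi r_n^{n+s+1}}\sim(2\pi)^{-3/4}e^{(L+1)^2}n^{-1/4}.\tag{10}$$

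Define

$$E_{nk}=\kappa_n\kappa_k\int_{|z|=r_n}\int_{|w|=r_k}X(z,w)\,(z/|z|)^{-n}(w/|w|)^k\,|dz||dw|.\tag{11}$$

**Proposition 5.** We have

$$|X(z,w)|\le Ce^{-c|z-w|-c\operatorname{dist}(w,a)},\qquad |E_{nk}|\le C\epsilon_n\epsilon_k,\quad \epsilon_n=n^{-1/4}e^{-c(\sqrt n-r_0)}.\tag{12}$$

The limit $R=\lim R_N$ exists and is positive, and

$$R_N=R\,\det(1+E)_{n,k\ge N}=R\,\big(1+O(e^{-c(\sqrt N-r_0)})\big).\tag{13}$$

*Proof.* Let $r=\operatorname{dist}(w,a\cup\{0\})$, so that $r\ge\frac12\operatorname{dist}(w,a)$. If $|z-w|\ge r/2$, use Lemma 4(ii). Otherwise use Lemma 4(iii) to delete all charges from $b$ and from $b_0$. The main terms cancel, because

$$\operatorname{Arg}\Big(1-\frac{a_j}z\Big)-\operatorname{Arg}\Big(1-\frac{a_j}w\Big)=\operatorname{Arg}\frac{z-a_j}{w-a_j}-\operatorname{Arg}\frac zw .$$

Indeed, the two sides are congruent modulo $2\pi$ and both lie in $(-\pi,\pi)$. This proves the bound on $X$. It implies $|X|\le C\sum_je^{-c|z-a_j|-c|w-a_j|}$, and integration gives the bound on $E$.

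Let $d_N=\det(1+E)_{n,k\ge N}$, defined by its Fredholm series. By Hadamard's inequality,

$$|d_N-1|\le\sum_{p\ge1}\frac{p^{p/2}}{p!}\Big(C\sum_{n\ge N}\epsilon_n^2\Big)^p\le Ce^{-c(\sqrt N-r_0)},$$

and $d_N$ is the limit of its finite sections.

For $f\in H$, let $\lambda_n(f)$ be $\Gamma(n+s+1)^{1/2}$ times the coefficient of $z^n$ in the Laurent series of $f(z)\prod(1-a_j/z)^{\nu_j}$ on $|z|>r_0$. Then

$$\lambda_n(f)=\kappa_n\int_{|z|=r_n}f\mu\, e^{i\phi}(z/|z|)^{-n}|dz|.$$

The term $-b_0$ contributes $-\delta_{nk}$ to (11). Hence $1+E$ is the Gram matrix of the functionals $\lambda_n$.

The Gram determinant of $\lambda_N,\dots,\lambda_{N'}$ is that of $\lambda_{N+1},\dots,\lambda_{N'}$ times the squared norm of $\lambda_N$ on $\bigcap_{N<k\le N'}\ker\lambda_k$. As $N'\to\infty$, these subspaces decrease to the polynomials of degree at most $N$. On that space the leading coefficient has squared norm $Z_N/Z_{N+1}$. Therefore

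$$d_N=d_{N+1}\,\Gamma(N+s+1)Z_N/Z_{N+1}=d_{N+1}R_N/R_{N+1}.$$

Since $d_N\to1$, this proves (13). ∎

Suppose that all charges and the points $z,w$ lie in the disc of radius $(1-\varepsilon)\sqrt N$. Then

$$\mu(z)K_N(z,w)\mu(w)=b(z,w)+O(e^{-c\sqrt N}).\tag{14}$$

For $z=w$ this follows from (9) and (13). The general case follows by Cauchy–Schwarz for the positive kernel $B-K_N$.

## 4. Moving the charges

We use a form of the Ward identity (compare [AHM]):

$$\partial_{a_j}\log T=-\nu_j\Big(\bar a_j+\int\frac{B(a_j,z)\,\omega(z)}{z-a_j}\,dA(z)\Big).\tag{15}$$

To prove it, let $p_n$ be the orthonormal polynomials. Then $\partial_{a_j}\log Z_N=-\nu_j\sum_{n<N}\int|p_n|^2\omega/(z-a_j)$. The polynomial $(p_n(z)-p_n(a_j))/(z-a_j)$ is orthogonal to $p_n$, so the sum equals $\int K_N(a_j,z)\omega/(z-a_j)$. Integrate along a path in $a$ and let $N\to\infty$, using $|K_N(z,w)|\le C/(\mu(z)\mu(w))$ for dominated convergence.

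**Invariance.** By (8), translation by $v$ multiplies the integrand of (15) by $e^{-(z-a_j)\bar v}$. By the reproducing property, the integral changes by $-\bar v$. So $\nabla\log T$ is translation invariant, and $\log T(a+v)-\log T(a)$ is independent of $a$.

At $a=(0,\dots,0)$ the gradient vanishes by radial symmetry, so it vanishes at every translate of that configuration. Hence $T$ is translation invariant. Rotation invariance is clear, and a direct computation gives

$$T(0,\dots,0)=\prod_jG(1+\nu_j)\big/G(1+s).\tag{16}$$

In particular $T=1$ for one charge.

If $a_j=0$, then $|B(0,z)|\omega(z)\le C\mu(z)/\mu(0)\le C\langle z\rangle^se^{-|z|^2/2}$. Thus $\nabla\log T$ is bounded, and $\log R$ is bounded on configurations of bounded diameter.

**Factorization up to a constant.** Let $I\sqcup J$ be a partition with $d=\operatorname{dist}(a_I,a_J)$ large. Take $j\in I$ and translate so that $a_j=0$. Let primes denote deletion of the charges in $J$, and let $g$ be as in the proof of Lemma 4(iii).

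By that lemma and the Gaussian bound above, the integral in (15) equals

$$\int\frac{B'(0,z)\,\omega'}{z}\,dA+\Pi'(\chi f)(0)+O(e^{-cd}),\qquad f(z)=\frac{g(z)/g(0)-1}{z}.$$

Here $\chi$ is a cutoff equal to $1$ on $|z|\le d/4$ and supported in $|z|\le d/2$, where $f$ is bounded. By (7) and Lemma 4(i), $\Pi'(\chi f)(0)=f(0)+O(e^{-cd})$. Also $f(0)=\sum_{l\in J}\nu_l/(a_j-a_l)$. The same argument applies to $j\in J$. Therefore

$$\Psi(a)=\log\frac{R(a)}{R(a_I)R(a_J)}\quad\text{satisfies}\quad|\nabla\Psi|\le Ce^{-cd}.$$

It follows that $\Psi(ta)$ converges as $t\to\infty$. The set $\{a:a_I\cap a_J=\emptyset\}$ is connected, and the variation of $\Psi$ along the dilate of a fixed path in it tends to zero. So the limit does not depend on $a$.

Collapse $a_I$ to one point and $a_J$ to another. By (16), the limit is $\Lambda(s_I,s_J)$, where

$$\Lambda(\alpha,\beta)=\lim_{x\to\infty}\log F_{\alpha,\beta}(x).$$

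Integrating the gradient bound along the dilation shows that $\Lambda$ is locally bounded and that

$$\Psi(a)=\Lambda(s_I,s_J)+O(e^{-cd})\qquad\text{if }d\ge\operatorname{diam}(a)/m.\tag{17}$$

Every configuration with $m\ge2$ has such a partition: project onto a diameter and cut at the largest gap. By induction on $m$, $\log R$ is bounded uniformly in $a$.

Finally, place charges $\alpha,\beta,\beta'$ at $0,t,2t$, split them in both ways, and let $t\to\infty$. This gives

$$\Lambda(\alpha,\beta)+\Lambda(\alpha+\beta,\beta')=\Lambda(\beta,\beta')+\Lambda(\alpha,\beta+\beta').\tag{18}$$

## 5. Complex exponents: proof of Theorem 1(a)

Let $Q=[1,2]^m\subset\Omega$.

**Lemma 6.** Consider a family of holomorphic functions on $\Omega$, each with a parameter $t\ge1$. If they are $O(t^C)$ on each compact set and $O(e^{-ct})$ on $Q$, then they are $O(e^{-c't})$ on each compact set.

*Proof.* For every compact $K\subset\Omega$ there are a compact $K'\subset\Omega$ and $\theta>0$ such that every holomorphic $f$ satisfies

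$$\sup_K|f|\le(\sup_Q|f|)^\theta(\sup_{K'}|f|)^{1-\theta}.$$

For a small polydisc about the centre of $Q$, this is the two-constants theorem applied in each variable in turn. The three-circles theorem along a chain of balls extends it to any $K$. ∎

Put $Y_N(z,w)=R_N\,\mu(z)K_N(z,w)\mu(w)$. By Heine's formula, $R_N$ and $Y_N$ are holomorphic on $\Omega$.

**Step 1: a polynomial bound.** Let $N$ be large, and let the charges and $z,w$ lie in the disc of radius $(1-\varepsilon)\sqrt N$. We claim that

$$|R_N|+|Y_N(z,w)|\le CN^C.\tag{19}$$

Take absolute values in the multiple integrals, and use Cauchy–Schwarz and (9). By (1), replacing $\nu$ by $\operatorname{Re}\nu$ changes the normalizing factors by at most $CN^C$. So it suffices to bound $R_N$ for real $\nu$, possibly with one extra unit charge.

Let $p(\zeta)=\sum_{n<N}(\zeta\bar a_j)^n/n!$. Markov's inequality for the Poisson law gives $p(a_j)\ge\varepsilon e^{|a_j|^2}$. Also

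$$|p(\zeta)|^2e^{-|\zeta|^2}\le e^{|a_j|^2}e^{-(|\zeta|-|a_j|)^2}.$$

By admissibility, the negative charges within $\delta/2$ of any point $\zeta$ have total charge greater than $-1$. Bound each of their factors using the nearest of them. This shows that the singularities of $\omega$ are integrable uniformly in $a$, and hence $\int|p|^2\omega\le CN^Ce^{|a_j|^2}$.

Therefore $K_N(a_j,a_j)\ge|p(a_j)|^2/\|p\|^2\ge cN^{-C}e^{|a_j|^2}$. By (9), we may raise $\nu_j$ by $1$ and lower $N$ by $1$ at the cost of a factor $CN^C$. After $m$ such steps $\nu\ge0$. There $R_N$ is bounded, by (13) and Section 4. This proves (19).

**Step 2: existence of the limits.** Let $t=1+\max(r_0,|z|,|w|)$ and $N\ge Ct^2$. By (13) and (14), $R_{N+1}-R_N$ and $Y_{N+1}-Y_N$ are $O(e^{-c\sqrt N})$ on $Q$. By (19) and Lemma 6, the same holds on compact subsets of $\Omega$.

Thus $R_N\to R$ and $Y_N\to Y$. The limits are holomorphic and of size $O(t^C)$, and $Y=Rb$ for $\nu\ge0$. The invariance of $R$ and the covariance (8) of $Y$ persist by analytic continuation. Consequently

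$$|R|\le C(1+\operatorname{diam}a)^C,\qquad |Y(z,w)|\le C\big(1+\operatorname{diam}(a,z,w)\big)^C.\tag{20}$$

**Step 3: $\Lambda=0$.** Apply Lemma 6 to $F_{\alpha,\beta}(x')-F_{\alpha,\beta}(x)$ for $1\le x\le x'\le4x$. It shows that $F_{\alpha,\beta}(x)$ converges as $x\to\infty$, locally uniformly for $\operatorname{Re}\alpha,\operatorname{Re}\beta>-1$. So $\Lambda$ is analytic, and we may differentiate in $\alpha$ under the limit.

We have $F_{0,\beta}=1$. To compute the derivative at $\alpha=0$, place $\beta>0$ at the origin. The orthogonal polynomials are then monomials. Let $\xi_n$ be a Gamma variable of shape $n+\beta+1$. Averaging $\log|z-\sqrt x|^2$ over circles, and using $\mathbb E\log\xi_n=(\Gamma'/\Gamma)(n+\beta+1)$, we get

$$\partial_\alpha F_{\alpha,\beta}(x)\big|_{\alpha=0}=\beta\log x-x+\sum_{n\ge0}\mathbb E\log^+\frac x{\xi_n}-\frac{G'}G(1+\beta)+\frac{G'}G(1).$$

The densities of the $\xi_n$ sum to $\mathbb P(\xi\le t)$, where $\xi$ is Gamma of shape $\beta$. So the first three terms equal

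$$\beta\log x-\int_0^x\log(x/t)\,\mathbb P(\xi>t)\,dt\ \longrightarrow\ \mathbb E(\xi\log\xi-\xi)=\beta\frac{\Gamma'}\Gamma(1+\beta)-\beta.$$

By the standard formula for the logarithmic derivative of $G$, this limit is $\frac{G'}G(1+\beta)-\frac{G'}G(1)$. Hence $\partial_1\Lambda(0,\beta)=0$.

Differentiating (18) at $\alpha=0$ now gives $\partial_1\Lambda(\beta,\beta')=0$. Since $\Lambda(0,\beta')=0$, we conclude that $\Lambda=0$.

**Step 4: proof of (3).** If $\operatorname{dist}(a_I,a_J)\ge\operatorname{diam}(a)/m$, then (3) follows from (17), (20) and Lemma 6. By induction on $m$, $R$ is uniformly bounded.

For a general partition $I\sqcup J$, choose a partition $P\sqcup P'$ of this special kind. By induction, both $R(a_P)R(a_{P'})$ and $R(a_I)R(a_J)$ equal the product of $R$ over the four intersections, up to the error in (3).

**Step 5: $Y$ is uniformly bounded.** We use induction on $m$, the case $m=0$ being explicit. By (20), we may assume that $\varrho=\operatorname{diam}(a,z,w)$ is large. If $|z-w|\ge\varrho/(4m)$, then $Y=O(e^{-c\varrho})$ by Lemmas 4(ii) and 6.

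Otherwise some charge is at distance at least $\varrho/2$ from $w$. Divide $[0,\varrho/2)$ into $m$ equal intervals. One of them contains no $|a_j-w|$. Let $J\neq\emptyset$ index the charges beyond that interval, and let $I$ index the rest. By Lemma 4(iii) and (3), on $Q$ we have

$$Y_a(z,w)=\Phi\,R(a_J)\,Y_{a_I}(z,w)+O(e^{-c\varrho}).$$

Here $\Phi$ is entire in $\nu$ and uniformly bounded on compact sets. By (20) and Lemma 6, the estimate holds on compact subsets of $\Omega$. This closes the induction.

**Step 6: proof of (4).** For complex $s$ and $|z|,|w|\ge1$, the kernel $b_0$ is bounded, because $|1/\Gamma(n+s+1)|\le C(n+1)^{-\operatorname{Re}s}/n!$. So

$$RX=e^{i\phi(z)-i\phi(w)}Y-Rb_0$$

is holomorphic and uniformly bounded. By Lemma 6, $RX$ and $RE$ obey (12) on compact subsets of $\Omega$. The identity $R_N=R\det(1+E)$ then continues analytically to $\{R\ne0\}$. It shows that $R_N$ is uniformly bounded wherever $|R|$ is bounded below.

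Suppose that $|R_{N_i}(a^i;\nu^i)|\to\infty$, with $\nu^i\to\nu^0\in\Omega$. By Montel's theorem we may assume $R(a^i;\cdot)\to R_*$. The limit is not identically zero, since $\log R$ is bounded on $Q$. Choose a small circle about $\nu^0$, in a complex line, on which $R_*$ has no zero. For large $i$, $R_{N_i}$ is bounded on the translate of this circle centred at $\nu^i$. This contradicts the maximum principle.

So $R_N$ is uniformly bounded, and (4) follows from (13) and Lemma 6. ∎

## 6. The edge: proof of Theorem 1(b)

Assume first that $\nu\ge0$.

**The limit kernel.** Fix $u$. By Lemma 4, the bracket in (2) is

$$O\big(e^{(|\zeta|^2+|\zeta'|^2)/2-c|\zeta|-c|\zeta'|}\big).$$

Also $|e_t(\zeta)|=\exp\big(-|\zeta|^2/2+(\operatorname{Re}\zeta-t/2)^2\big)$. Hence (2) converges, does not depend on the lines, and is analytic in $t$ in a strip about $\mathbb R$. Choosing $\operatorname{Re}\zeta=t/2+\text{const}$, and likewise for $\zeta'$, shows that it decays exponentially in $t,t'\ge 0$. By (8),

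$$\mathcal E_{u+v}(t,t')=\mathcal E_u(t-2v,t'-2v)\qquad(v\in\mathbb R).\tag{21}$$

**Convergence for each cluster.** Choose $L$ with $r_0\le\sqrt N+L$. Write $E=\sum_kE^{(k)}$, where $E^{(k)}$ is the part of (11) in which $v_k$ is the centre nearest to $w$.

Identify sequences indexed by $n\ge N$ with step functions of $t>0$, through $n=N+\lfloor t\sqrt N\rfloor$. Then $E^{(k)}$ has kernel $\sqrt NE^{(k)}_{nn'}$. By (12), this kernel is bounded by $Ce^{-c\sqrt t-c\sqrt{t'}}$. For a bulk cluster it tends to zero, since $r_0$ may be replaced by $|v_k|$ in the estimate for $E^{(k)}$.

For an edge cluster, put $z=r_ne^{i(\theta_k+y/r_n)}$ and $\zeta=e^{-i\theta_k}z-\sqrt N$, and define $\zeta'$ from $w$ in the same way. For fixed $t$ and $y$,

$$\zeta\to t/2+L+1+iy,\qquad \sqrt N\operatorname{Im}\zeta-ny/r_n\to y(L+1-t/2).$$

Use Lemma 4(iii) to delete the other clusters from $b$ and the charge from $b_0$. The contributions of the deleted charges to $\Phi$ and to $e^{i\phi(z)-i\phi(w)}$ tend to $1$. By (8) and the continuity of $B$ in the configuration, $e^{-i\sqrt N\operatorname{Im}(\zeta-\zeta')}X(z,w)$ tends to $e^{-(|\zeta|^2+|\zeta'|^2)/2}$ times the bracket in (2), with $u=u_{J_k}$.

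On the limiting line,

$$e_t(\zeta)=\exp\big(-|\zeta|^2/2+(L+1)^2+iy(L+1-t/2)\big).$$

So (10), (12) and dominated convergence give

$$\sqrt N\,e^{i(n-n')\theta_k}E^{(k)}_{nn'}\to\mathcal E_{u_{J_k}}(t,t').$$

The convergence is dominated, so it also holds in Hilbert–Schmidt norm. By Hadamard's inequality, the Fredholm determinants converge as well.

**Different clusters decouple.** For two edge clusters, $\sqrt N|e^{i\theta_k}-e^{i\theta_l}|\to\infty$. Summing a geometric series shows that multiplication by $e^{in(\theta_k-\theta_l)}$ tends weakly to zero on $L^2(0,\infty)$. Approximating the limit kernels by finite rank operators, we get $E^{(k)}E^{(l)}\to0$ in trace norm. Hence $\prod_k(1+E^{(k)})=1+E+o(1)$ in trace norm.

Now $\det(1+A)=\det_2(1+A)e^{\operatorname{tr}A}$, and $\det_2$ is Lipschitz on Hilbert–Schmidt bounded sets. The traces and Hilbert–Schmidt norms here are bounded, so

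$$\det(1+E)=\prod_k\det(1+E^{(k)})+o(1).$$

By (3), invariance and continuity, $R(a)\to\prod R(u_{J_k})$. With (13), this proves (5) for $\nu\ge0$.

Since $R_N$ is bounded, Vitali's theorem gives convergence on $\Omega$. The case of one cluster provides the continuation of $R^{\rm e}$, and (5) follows on $\Omega$.

**Positivity.** Let $\nu\ge0$. As a limit of Gram matrices, $1+\mathcal E_u$ is nonnegative on $L^2(0,\infty)$ for every $u$. By (21) it is also nonnegative on $L^2(-1,\infty)$.

Let $f$ be a null vector in $L^2(0,\infty)$. Its quadratic form vanishes, so its extension by zero is a null vector in $L^2(-1,\infty)$. The analytic function $\mathcal E_uf=-f$ then vanishes on $(-1,0)$, and so $f=0$. Thus $R^{\rm e}(u)>0$.

For real $\nu\in\Omega$, (9) and Lemma 4(i) give $R_N(a;\nu)\ge cR_{N-m}(a;\nu_1+1,\dots,\nu_m+1)$. So the limit is positive in this case too. ∎

## 7. The Painlevé equations: proof of Theorem 2

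### One charge at the edge

Let $\nu>0$, $u=0$ and $\eta=\bar\zeta'$. The bracket in (2) is

$$\sum_{n\ge0}\frac{(\zeta\eta)^{n+\nu}}{\Gamma(n+\nu+1)}-e^{\zeta\eta}=-\frac{\zeta^\nu}{\Gamma(\nu)}\int_0^\infty(\eta+\tau)^{\nu-1}e^{-\zeta\tau}d\tau.$$

For positive $\zeta,\eta$ this is the incomplete gamma integral. It continues analytically to $\operatorname{Re}\zeta,\operatorname{Re}\eta>0$.

On any vertical line in the right half-plane [DLMF, §12.5],

$$\int\zeta^\nu e^{\zeta^2/2-t\zeta}|d\zeta|=\sqrt{2\pi}\,e^{-t^2/4}D_\nu(t).$$

Applying this in $\zeta$ and in $\eta+\tau$ gives

$$\mathcal E_0(t,t')=-\frac1{\sqrt{2\pi}\,\Gamma(\nu)}\int_0^\infty e^{\tau(t'-t)/2}D_\nu(t+\tau)D_{\nu-1}(t'+\tau)\,d\tau.$$

Let $\Theta$ be the numerator of $\mathcal K_\nu$. The relations $D_\nu'=-\frac t2D_\nu+\nu D_{\nu-1}$ and $D_{\nu-1}'=\frac t2D_{\nu-1}-D_\nu$ give

$$\frac d{d\tau}\Big[e^{\tau(t'-t)/2}\Theta(t+\tau,t'+\tau)\Big]=(t'-t)e^{\tau(t'-t)/2}D_\nu(t+\tau)D_{\nu-1}(t'+\tau).$$

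Hence $\mathcal E_0=-\mathcal K_\nu$. By (21), $R^{\rm e}(u)=F_\nu(-2u)$ for real $u$. Both sides are holomorphic in $\nu$, so the identity holds for $\operatorname{Re}\nu>-1$.

Since $F_\nu(+\infty)=1$, Theorem 1(b) applied along subsequences gives the uniform asymptotics. It also gives positivity for real $\nu$.

By [XXZ, Theorem 1.6], for real $\nu$ the function $\tilde\sigma(x)=\frac d{dx}\log F_\nu(\sqrt2x)$ satisfies

$$(\tilde\sigma'')^2+4(\tilde\sigma')^2(\tilde\sigma'+2\nu)=4(x\tilde\sigma'-\tilde\sigma)^2.$$

Rescaling gives the equation in (a). It extends to complex $\nu$ by analyticity.

### Two charges in the bulk

First let $\alpha,\beta\in[3,4]$. Then $\omega$ and $\omega/(z-a_j)$ are $C^3$ in $a$, with derivatives bounded by $C\mu^2$ locally in $a$. The scalar product of $H$ is therefore differentiable in operator norm, which justifies the differentiations below. The computation follows the pattern of the deformation theory in [JMMS].

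Write $(f,g)=\int f\bar g\,\omega\,dA$, and put

$$k_j=B(\cdot,a_j),\qquad g_j=(1-\Pi)\frac1{z-a_j},\qquad B_{ij}=k_j(a_i),\qquad P_{ij}=(g_j,g_i).$$

Let $S_{ij}$ be the value of $(z-a_j)g_j$ at $a_i$, so that $S_{jj}=1$. For $f\in H$,

$$(1-\Pi)\frac f{z-a_j}=f(a_j)g_j.\tag{22}$$

By Lemma 4(ii), $\mu g_j$ decays exponentially, so $(z-a_j)g_j\in H$. For a polynomial $f$, the identity $\int\bar\partial(g_j\bar f\omega)\,dA=0$ and (22) give $(zg_j,f)=\sum_i\nu_iP_{ij}\overline{f(a_i)}$. Therefore $(z-a_j)g_j=\sum_i\nu_iP_{ij}k_i$, and

$$S_{ij}=\alpha B_{i1}P_{1j}+\beta B_{i2}P_{2j}.\tag{23}$$

Let $\Delta=a_1-a_2$ and $\mathcal D=\partial_{a_1}-\alpha/(z-a_1)$, so that $\partial_{a_1}(f\omega)=(\mathcal Df)\omega$. Differentiate the identities $(k_j,f)=\overline{f(a_j)}$ and $(g_2,f)=0$, for $f\in H$. This shows that $\mathcal Dk_j$ and $\mathcal Dg_2$ are orthogonal to $H$. Their residues at $a_1$ and $a_2$ then determine them:

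$$\mathcal Dk_j=-\alpha B_{1j}g_1,\qquad \mathcal Dg_2=\frac\alpha\Delta(g_2-S_{12}g_1).\tag{24}$$

For $j=2$, the integral in (15) is the value of $(z-a_2)^{-1}-g_2$ at $a_2$. Its complex conjugate is $(k_2,(z-a_2)^{-1})$. Differentiating both in $a_1$ with (24), we find

$$\sigma-x\sigma'=\Delta^2\partial_{a_1}\partial_{a_2}\log F=\alpha\beta S_{12}S_{21},\qquad -\sigma'=\partial_{a_1}\bar\partial_{a_2}\log F=\alpha\beta B_{12}P_{21}=:q.$$

Since $q$ is real, it also equals $\alpha\beta B_{21}P_{12}$. From $S_{11}=S_{22}=1$ we get $\alpha^2B_{11}P_{11}=\alpha-q$ and $\beta^2B_{22}P_{22}=\beta-q$. Put

$$A_+=\alpha^2\beta^2B_{11}B_{22}|P_{12}|^2,\qquad A_-=\alpha^2\beta^2|B_{12}|^2P_{11}P_{22}.$$

Then, using (23),

$$A_+A_-=q^2(\alpha-q)(\beta-q),\qquad \sigma-x\sigma'=q(\alpha+\beta-2q)+A_++A_-.$$

Next, (24) and $P_{12}=(g_2,(z-a_1)^{-1})$ give

$$\Delta\,\partial_{a_1}B_{21}=\alpha(B_{11}S_{21}-B_{21}),\qquad \Delta\,\partial_{a_1}P_{12}=\alpha(P_{12}-S_{12}P_{11}).$$

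Consequently

$$-x\sigma''=\Delta\,\partial_{a_1}q=\alpha^2\beta\,(B_{11}S_{21}P_{12}-B_{21}S_{12}P_{11})=A_+-A_-.$$

Equation (6) is now the identity $(A_+-A_-)^2=(A_++A_-)^2-4A_+A_-$.

To continue (6) in $\alpha,\beta$, we need convergence of the $x$-derivatives. Take $a=(0,\sqrt x)$ and rescale the integration variables by $\sqrt x$. Then $Z_N$ is $x^{N(N+1)/2+Ns}$ times a Laplace transform in $x$, and so is holomorphic for $\operatorname{Re}x>0$. If $\operatorname{Re}x$ lies in a compact subset of $(0,\infty)$ and $|\operatorname{Im}x|\le1/N$, this representation gives

$$|Z_N(x;\nu)|\le CZ_N(\operatorname{Re}x;\operatorname{Re}\nu).$$

By (19) and Cauchy's estimates, each $x$-derivative of $T_N$ is polynomially bounded in $N$. Since $T_{N+1}-T_N=O(e^{-c\sqrt N})$, the interpolation inequality

$$\|f^{(k)}\|_\infty\le C\big(\|f\|_\infty+\|f\|_\infty^{1/2}\|f^{(2k)}\|_\infty^{1/2}\big)$$

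shows that all these derivatives converge.

So $F_{\alpha,\beta}$ is smooth in $x$, with derivatives holomorphic in $(\alpha,\beta)$. After clearing denominators, (6) is a polynomial identity in these derivatives. It therefore holds for all $\operatorname{Re}\alpha,\operatorname{Re}\beta>-1$.

The behaviour at infinity is (3). The behaviour at zero follows from (16), continuity in $a$ for $\nu\ge0$, and Vitali's theorem. Positivity follows from Theorem 1(b). ∎

## 8. Linear statistics: proof of Theorem 3

Let $h$ be real, bounded and measurable, with compact support. Write $Z_N(a;h)$ for $Z_N$ with the weight $\omega e^h$, and put

$$\tilde R_N(a;h)=R_N(a)\,\frac{Z_N(a;h)}{Z_N(a;0)}\,\frac{Z_N(\emptyset;0)}{Z_N(\emptyset;h)}.$$

This is holomorphic in $\nu$, because $Z_N(a;0)$ cancels. By (1), we must show that $\tilde R_N\to e^{-\sum\nu_jf(z_j)}$ when $a_j=\sqrt Nz_j$ and $h=f(\cdot/\sqrt N)$.

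Suppose the charges and the support of $h$ lie in the disc of radius $(1-\varepsilon)\sqrt N$, and let $\nu\ge0$. For the weight $\omega e^h$, Lemma 4 gives $|X(z,w)|\le Ce^{-c|z|-c|w|}$ on the circles in (11). So the proofs of (13) and (14) apply to this weight, with error $O(e^{-c\sqrt N})$.

Let $\rho_{a,h}(z)=B(z,z)\omega(z)e^{h(z)}$, where $B$ is the kernel for this weight. Differentiating $\log Z_N(a;th)$ in $t$ and using (14), we get

$$\tilde R_N=R(a)\,e^{\mathcal I(a;h)}\big(1+O(e^{-c\sqrt N})\big),\qquad \mathcal I(a;h)=\int_0^1\!\!\int h\,(\rho_{a,th}-\rho_{\emptyset,th})\,dA\,dt.\tag{25}$$

By Lemma 4(iii), the integrand is $O(e^{-c\operatorname{dist}(z,a)})$, so $\mathcal I$ is bounded.

The argument of Step 1 now gives $|\tilde R_N|\le CN^C$ for complex $\nu$. The only new point is that lowering $N$ by $1$ changes $Z_N(\emptyset;0)/Z_N(\emptyset;h)$ by a bounded factor. This holds because $Z_N/Z_{N-1}$ is the least squared norm of a monic polynomial of degree $N-1$.

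Consider one charge $\nu$ at the origin. As in Step 2, $\tilde R_N(0;h)$ converges to a holomorphic function $U_\nu(h)$ on $\operatorname{Re}\nu>-1$. It equals $e^{\mathcal I(0;h)}$ for $\nu\ge0$, and it is $O(r^C)$ if $h$ is supported in $|z|\le r$, with $r\geq1$.

Put $h_k=h\mathbf 1_{|z|<2^k}$. By Lemma 4(iii), on $Q$ we have

$$U_\nu(h_{k+1})-U_\nu(h_k)=O(e^{-c2^k}).$$

Lemma 6 extends this to complex $\nu$. Summing over $k$ shows that $U_\nu(h)$ is bounded in terms of $\sup|h|$ alone, locally uniformly in $\nu$.

Now take $a_j=\sqrt Nz_j$ and $h=f(\cdot/\sqrt N)$. Lemma 4(iii) gives $\mathcal I(a;h)=\sum_j\mathcal I(a_j;h)+O(e^{-c\sqrt N})$. By (3), (25) and Lemma 6,

$$\tilde R_N(a;h)=\prod_jU_{\nu_j}\big(h(a_j+\cdot)\big)+O(e^{-c\sqrt N})\qquad\text{for }\operatorname{Re}\nu_j>-1.$$

It remains to find the limit of each factor. Let $\nu_j>0$. The function $h(a_j+\cdot)$ tends locally uniformly to the constant $f(z_j)$, and a constant perturbation does not change $\rho$. By Lemma 4(iii) and the monotonicity of $B(z,z)$ in the weight, the densities in (25) converge pointwise to the unperturbed ones. These are $\mathbb P(\xi\le|z|^2)$, with $\xi$ Gamma of shape $\nu_j$, and $1$. Dominated convergence gives

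$$\mathcal I(a_j;h)\to-f(z_j)\int_0^\infty\mathbb P(\xi>t)\,dt=-\nu_jf(z_j).$$

By Vitali's theorem, $U_{\nu_j}(h(a_j+\cdot))\to e^{-\nu_jf(z_j)}$ for all $\operatorname{Re}\nu_j>-1$. ∎
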